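\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage{url}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\U}{\mathrm{U}}

\title[Equations solvable in a finite overgroup]{Equations with nontrivial content \\ are solvable in a finite overgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

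\begin{abstract}
The \textit{content} of an equation $w(x_1,\ldots,x_k)=1$ with coefficients in a group $G$ is the element of the free group that remains when the coefficients are erased.  Klyachko and Thom conjectured that if $G$ is finite and the content is nontrivial, then the equation has a solution in a finite group containing $G$.  This was known for contents outside the third term of the lower central series.  We prove it for every nontrivial content, and extend it to systems.

To an equation we attach a matrix of word polynomials in \emph{commuting} variables, using a virtually abelian quotient of the free group.  A nonzero maximal minor of this matrix turns the equation into a recurrence that can be solved in unitary matrices.  The twisted Lang--Weil estimate then yields a periodic solution over a finite field.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be the free group on $x_1,\ldots,x_k$.  An \textit{equation over a group} $G$ is a formula
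\[ w(x_1,\ldots,x_k)=1, \qquad w\in G*F. \]
It is \textit{solvable in a finite overgroup} if it has a solution in some finite group containing $G$.  For instance, if $G$ is finite and $a\in G$, then $x^2=a$ has a solution in the wreath product $G\wr(\Z/2\Z)$, in which $G$ sits diagonally.  On the other hand, no overgroup contains a solution of
\[ xax^{-1}=b \]
when $a$ and $b$ have different orders.

What distinguishes these two equations is their \textit{content}, the image of $w$ under the homomorphism $G*F\to F$ that kills $G$.  The first has content $x^2$, and the second has content $1$.  Klyachko and Thom proposed that trivial content is the only source of obstructions.

\begin{conjecture}[\cite{KT}]\label{conj:KT}
An equation with nontrivial content over a group $G$ has a solution in some group containing $G$.  If $G$ is finite, this group can be chosen finite.
\end{conjecture}

Nitsche and Thom \cite{NT} proved the first assertion for a class of groups that includes all finite groups, but the overgroups they construct are in general infinite.  To our knowledge, the second assertion was known only for contents outside $F'$, by the theorem of Gerstenhaber and Rothaus \cite{GR}, and more generally for contents outside $[F,F']$, by \cite{KT}.  Our main result proves the second assertion in full.

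\begin{theorem}\label{thm:main}
Every equation with nontrivial content over a finite group is solvable in a finite overgroup.
\end{theorem}

We start from an idea of Hillar, Levine and Rhea \cite{HLR}.  They substitute affine maps for the letters of a word and obtain a \textit{word polynomial} in commuting variables, which is an abelianized Fox derivative.  Reducing modulo primes and applying Weil's bound, they turn information about this polynomial into finite groups suited to the equation.  In their work, zeros of the polynomial give groups in which the equation has no solution.  Here we use nonvanishing to produce solutions.

The word polynomials of a content $r$ are the images of its Fox derivatives $\partial_1r,\ldots,\partial_kr$ in $\Z[F/F']$.  They all vanish when $r\in F''$, so we must allow quotients other than $F/F'$.

\begin{definition}\label{def:independent}
Let $N$ be a normal subgroup of $F$.  Elements $r_1,\ldots,r_m$ of $F$ are \textit{independent modulo $N$} if they lie in $N$ and the $m$ rows
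\[ (\partial_1 r_j,\ldots,\partial_k r_j), \qquad j=1,\ldots,m, \]
are linearly independent in the left $\Z[F/N]$-module $\Z[F/N]^k$.
\end{definition}

When $F/N$ is virtually abelian, this says that a certain matrix of Laurent polynomials has a nonzero maximal minor.  That is all we need in order to solve the equations, whatever their coefficients may be.

\begin{theorem}\label{thm:criterion}
Let $G$ be a group of permutations of $d$ points, and let $w_1,\ldots,w_m\in G*F$.  Suppose that their contents are independent modulo a normal subgroup $N$ for which $F/N$ is virtually abelian.  Then for all but finitely many primes $p$, the system
\[ w_1=\cdots=w_m=1 \]
has a solution in a finite permutational wreath product $\GL_d(\F_q)\wr Q$, where $q$ is a power of $p$, the group $Q$ is a quotient of $F/N$, and $G$ is embedded diagonally by permutation matrices.
\end{theorem}

For $N=F$, the hypothesis says that the matrix of exponent sums has rank $m$.  This is the condition of Gerstenhaber and Rothaus.  Theorem~\ref{thm:main} follows because every nontrivial element of $F$ is independent modulo a suitable $N$.

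\begin{example}\label{ex:recurrence}
Take $a,b,c$ in a finite group $G$, and consider
\[ (xax)\,y\,(x^{-2}bx^{-2})\,y\,(xcx)\,y^{-2}=1. \]
The content $r=x^2yx^{-4}yx^2y^{-2}$ lies in $[F,F']$.  Its word polynomial with respect to $x$ is
\[ (1+x)(1-y)(1-x^{-2}y), \]
so $r$ is independent modulo $F'$.  If we look for a solution in which $y$ is a shift and $x$ is a sequence $(z_n)_{n\in\Z}$ of matrices, the equation becomes the recurrence
\[ (z_naz_n)\,(z_{n+1}^{-2}bz_{n+1}^{-2})\,(z_{n+2}cz_{n+2})=1. \]
Its exponent sums $2,-4,2$ are the coefficients of $2(1-y)^2$, the word polynomial at $x=1$.  Since this is nonzero, any finite part of the recurrence can be solved in unitary matrices by \cite{GR}.  To get a finite group we need a periodic solution.  Here \cite{GR} gives nothing, because for each period the circulant matrix of exponent sums is singular.  We will instead find a periodic solution over a finite field.
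\qed \end{example}

\begin{example}\label{ex:deep}
Write $[u,v]=uvu^{-1}v^{-1}$, and let
\[ r=\big[\,[x,y],\ x[x,y]x^{-1}\big]\in F''. \]
Both word polynomials of $r$ are zero.  Let $K$ be the subgroup of index two with basis $\alpha=x$, $\beta=yxy^{-1}$, $\gamma=y^2$.  Then $r=[\alpha\beta^{-1},\alpha^2\beta^{-1}\alpha^{-1}]$ lies in $K'$, and its word polynomial with respect to $\beta$ is
\[ \alpha\beta^{-1}(\alpha-1)(1-\alpha\beta^{-1})\neq 0. \]
By Lemmas~\ref{lem:magnus} and~\ref{lem:domain} below, $r\notin K''$ and $r$ is independent modulo $K'$.  Thus Theorem~\ref{thm:criterion} applies to every equation with content $r$.
\qed \end{example}

The argument for a single equation extends to systems whose contents lie at a common depth of the derived series $F^{(0)}=F$, $F^{(c+1)}=(F^{(c)})'$.

\begin{corollary}\label{cor:systems}
If the contents of a finite system of equations over a finite group are independent modulo $F^{(c)}$ for some $c\geq0$, then the system is solvable in a finite overgroup.
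\end{corollary}

Theorem~\ref{thm:main} also gives a Freiheitssatz for profinite completions.

\begin{corollary}\label{cor:profinite}
Let $B$ be any group, let $w\in B*F$ have nontrivial content, and let $\Gamma=(B*F)/\langle\!\langle w\rangle\!\rangle$.  Then the map of profinite completions $\widehat B\to\widehat\Gamma$ is injective.  In particular, if $B$ is residually finite, then $w=1$ has a solution in a residually finite group containing $B$.
\end{corollary}

Section~\ref{sec:background} reviews earlier work and the origin of our tools.  In section~\ref{sec:wordpoly} we construct the virtually abelian quotients and the word polynomials.  Section~\ref{sec:lifting} explains how an equation becomes a recurrence, and section~\ref{sec:paths} shows that algebraic recurrences have periodic solutions over finite fields.  These pieces are assembled in section~\ref{sec:proof}.  The corollaries are proved in section~\ref{sec:further}.

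\section{Background and Motivation}\label{sec:background}

A finite system of equations is called \emph{nonsingular} if the rows of its matrix of exponent sums are linearly independent.  (In \cite{KT} this word is used for a single equation with nontrivial content; we keep the older meaning.)  The basic existence theorem is proved by computing the degree of a map, and it is the only result from this section that we use later.

\begin{theorem}[Gerstenhaber--Rothaus \cite{GR}]\label{thm:GR}
A finite nonsingular system of equations with coefficients in the unitary group $\U(d)$ has a solution in $\U(d)$.
\end{theorem}

The theorem is stated in \cite{GR} for square systems, and the general case follows by setting surplus unknowns equal to $1$.  When the coefficients lie in a finite group, Gerstenhaber and Rothaus reduce the solution modulo a prime and so obtain a finite overgroup.

A single equation with content in $F'$ has all exponent sums zero.  Klyachko and Thom \cite{KT} nevertheless found a topological argument, based on the cohomology of the commutator map of a unitary group of prime degree.  It solves equations in two unknowns with content outside $[F,F']$, and it too yields finite overgroups.  The case of more unknowns follows by setting all but two equal to $1$.

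Nitsche and Thom \cite{NT} took a different route.  They lift a system to a covering of the presentation complex of its contents.  If the covering has no second homology, then all finite parts of the lifted system are nonsingular.  This proves the first assertion of Conjecture~\ref{conj:KT} for Connes-embeddable groups.  Related uses of wreath products and coverings go back to Levin \cite{Levin} and Howie \cite{Howie}.  A recent preprint \cite{OpenAI} announces that nonsingular systems are solvable over arbitrary groups, which would remove the restriction on $G$.  It does not bear on the second assertion, because for a content in $F'$ the covering has to be infinite (see the remark in section~\ref{sec:lifting}).

Keeping the overgroup in the same class as $G$ is a real constraint.  For example, an equation of exponent sum $1$ over a metabelian group need not have a solution in any metabelian overgroup \cite{KMR}; see \cite{KMO} for further results of this kind.

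Our proof uses the lifting argument of \cite{NT} and adds two steps to it.  The first shows, by means of word polynomials, that one can always use an infinite cyclic covering of a finite covering.  Besides \cite{HLR}, a precursor is the work of Elkasapy and Thom \cite{ET}, who use such polynomials to show that coefficient-free words outside $F''$ are surjective on infinitely many special unitary groups.  The second step closes up the one remaining infinite direction.  The device of obtaining periodic points from the Frobenius map is borrowed from Borisov and Sapir \cite{BS}, who used it to prove that mapping tori of free group endomorphisms are residually finite.  We need it for correspondences instead of maps, and for these the required theorem is due to Hrushovski \cite{Hrushovski}.

\section{The word polynomials}\label{sec:wordpoly}

Let $\xi_1,\ldots,\xi_k$ be a basis of a free left $\Z[F]$-module.  The Fox derivatives $\partial_ir\in\Z[F]$ of $r\in F$ are defined by the affine substitution
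\[ x_i\longmapsto \begin{bmatrix} x_i&\xi_i\\0&1\end{bmatrix}, \qquad
   r\longmapsto \begin{bmatrix} r&\sum_i(\partial_ir)\,\xi_i\\0&1\end{bmatrix}. \]
Explicitly, for any spelling of $r$ as a word, reduced or not,
\begin{equation}\label{eq:fox}
\partial_ir=\sum_{r=ux_iv}u\ -\sum_{r=ux_i^{-1}v}ux_i^{-1},
\end{equation}
where the sums run over the occurrences of $x_i$ and of $x_i^{-1}$.  We use the following classical fact.

\begin{lemma}[Magnus \cite{Magnus}, Fox \cite{Fox}]\label{lem:magnus}
Let $N$ be a normal subgroup of $F$.  An element $r\in F$ lies in $N'$ if and only if $\partial_1r,\ldots,\partial_kr$ all vanish in $\Z[F/N]$.
\end{lemma}

The next two lemmas are also well known.  We include their short proofs.

\begin{lemma}\label{lem:domain}
If $K$ is a normal subgroup of finite index in $F$, then $F/K'$ is torsion-free and virtually abelian, and $\Z[F/K']$ has no zero divisors.
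\end{lemma}

\begin{proof}
The subgroup $K/K'$ is free abelian of finite rank and has finite index.  Suppose that $g^n\in K'$ with $n\geq1$, and let $H=\langle g,K\rangle$.  Then $g^n\in H'$.  Since $H$ is free, $H/H'$ is torsion-free, so $g\in H'$.  As $H/K$ is cyclic, we have $H'\subseteq K$.  Thus $g\in K$, and since $K/K'$ is torsion-free, $g\in K'$.

The last claim follows from the theorem of Farkas and Snider \cite{FS} that the group algebra of a torsion-free polycyclic-by-finite group over a field of characteristic zero has no zero divisors.  The virtually abelian case is due to Brown \cite{Brown}.
\end{proof}

\begin{lemma}\label{lem:chain}
Let $N_1\supseteq N_2\supseteq\cdots$ be normal subgroups of $F$ with intersection $N$.  Every nonzero element of $\Z[F/N]$ has nonzero image in $\Z[F/N_\nu]$ for all large $\nu$.  Moreover, $\bigcap_\nu N_\nu'=N'$.
\end{lemma}

\begin{proof}
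A finite subset of $F/N$ maps injectively to $F/N_\nu$ for large $\nu$, which gives the first claim.  If $r\notin N'$, then by Lemma~\ref{lem:magnus} some $\partial_ir$ is nonzero in $\Z[F/N]$.  It is then nonzero in some $\Z[F/N_\nu]$, and so $r\notin N_\nu'$.
\end{proof}

Together they let us pass from a free solvable group to a virtually abelian group without creating zero divisors.

\begin{proposition}\label{prop:quotient}
Let $c\geq0$, and let $\delta$ be a nonzero element of $\Z[F/F^{(c)}]$.  There is a normal subgroup $N\supseteq F^{(c)}$ of $F$ such that $F/N$ is virtually abelian, $\Z[F/N]$ has no zero divisors, and $\delta$ has nonzero image in $\Z[F/N]$.
\end{proposition}

\begin{proof}
We induct on $c$.  For $c=0$, take $N=F$.

Suppose the proposition holds for $c$.  Finitely generated virtually abelian groups are residually finite.  Applying the proposition to the elements $\delta=g-1$, we see that $F/F^{(c)}$ is residually finite.  As it is countable, there is a chain $K_1\supseteq K_2\supseteq\cdots$ of normal subgroups of finite index in $F$ with intersection $F^{(c)}$.  By Lemma~\ref{lem:chain}, the subgroups $K_\nu'$ have intersection $F^{(c+1)}$.  By the same lemma, a given nonzero element of $\Z[F/F^{(c+1)}]$ has nonzero image in some $\Z[F/K_\nu']$.  Take $N=K_\nu'$ and apply Lemma~\ref{lem:domain}.
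\end{proof}

Now suppose that $S=F/N$ is virtually abelian and that $r_1,\ldots,r_m\in N$.  Choose a free abelian subgroup $A$ of finite index $e$ in $S$, and write
\[ S=As_1\sqcup\cdots\sqcup As_e. \]
The ring $\Z[A]$ is a ring of Laurent polynomials in finitely many commuting variables, and $\Z[S]$ is a free left $\Z[A]$-module with basis $s_1,\ldots,s_e$.  We define the \emph{word polynomials} $P_{(a,j),(b,i)}\in\Z[A]$ by
\begin{equation}\label{eq:wordpoly}
s_a\,\partial_ir_j=\sum_{b=1}^e P_{(a,j),(b,i)}\,s_b \qquad\text{in }\Z[S].
\end{equation}
They form a matrix $P$ with $em$ rows and $ek$ columns.  For a positive word in two letters and $S=A=F/F'$, one of the two entries of $P$ is the polynomial of \cite{HLR}.

The advantage of commuting variables is that they can be specialized to a single variable.  If $\Omega$ is a right $F$-set, we write $\Z\Omega$ for the corresponding right $\Z[F]$-module.

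\begin{lemma}\label{lem:onevariable}
Suppose that $F/N$ is virtually abelian and that $r_1,\ldots,r_m$ are independent modulo $N$.  Then there is a right action of $F$ on $\Omega=\Z\times\{1,\ldots,e\}$ with the following properties.
\begin{enumerate}
\item The subgroup $N$ acts trivially.
\item The action commutes with the shift $T:(n,a)\mapsto(n+1,a)$.
\item The vectors
\[ (\omega\cdot\partial_1r_j,\ldots,\omega\cdot\partial_kr_j)\in(\Z\Omega)^k, \qquad \omega\in\Omega,\ \ 1\leq j\leq m, \]
are linearly independent over $\Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that the rows of $P$ satisfy a linear relation with coefficients $\lambda_{a,j}\in\Z[A]$.  By (\ref{eq:wordpoly}), the elements $\lambda_j=\sum_a\lambda_{a,j}s_a$ satisfy $\sum_j\lambda_j\,\partial_ir_j=0$ for all $i$.  Hence every $\lambda_j$ is zero, and so is every $\lambda_{a,j}$.  Since $\Z[A]$ is a commutative domain, $P$ has a nonzero minor $\Delta$ of size $em$.

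Choose a homomorphism $\phi:A\to\Z$ that is injective on the finite support of $\Delta$.  The substitution $\alpha\mapsto T^{\phi(\alpha)}$ sends $\Delta$ to a nonzero element of $\Z[T^{\pm1}]$.  It therefore sends $P$ to a matrix $P^\phi$ whose rows are linearly independent over $\Z[T^{\pm1}]$.

For $s\in S$, define
\[ (n,a)\cdot s=(n+\phi(\alpha),\,b), \qquad\text{where } s_as=\alpha s_b,\ \ \alpha\in A. \]
This is a right action of $S$, and the resulting action of $F$ satisfies (1) and (2).  The shift makes $\Z\Omega$ a free $\Z[T^{\pm1}]$-module with basis $(0,1),\ldots,(0,e)$.  In this basis, the vector in (3) indexed by $\omega=(n,a)$ and $j$ is $T^n$ times row $(a,j)$ of $P^\phi$.  This proves (3).
\end{proof}

\section{Lifting an equation}\label{sec:lifting}

In this section we put the covering argument of \cite{NT} in a form suited to Fox derivatives.  Let $\Omega$ be a nonempty right $F$-set, and introduce an unknown $z_{\omega,i}$ for each $\omega\in\Omega$ and $1\leq i\leq k$.

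Fix a spelling of $w\in G*F$ as a product of letters $x_i^{\pm1}$ and elements of $G$.  The \emph{lift} $w^\omega$ is obtained by placing a marker at $\omega$ and reading $w$ from left to right.  If the marker is at $\eta$, then
\begin{itemize}
\item on reading $x_i$, we write $z_{\eta,i}$ and move the marker to $\eta x_i$;
\item on reading $x_i^{-1}$, we write $z_{\eta x_i^{-1},i}^{-1}$ and move the marker to $\eta x_i^{-1}$;
\item on reading $g\in G$, we write $g$ and leave the marker in place.
\end{itemize}

\begin{lemma}\label{lem:exponents}
If $w$ has content $r$, then the exponent sum of $z_{\eta,i}$ in $w^\omega$ is the coefficient of $\eta$ in $\omega\cdot\partial_ir$.
\end{lemma}

\begin{proof}
Erasing the coefficients from $w$ gives a spelling of $r$.  After reading a prefix with content $u$, the marker is at $\omega u$.  The claim is now formula (\ref{eq:fox}).
\end{proof}

\begin{lemma}\label{lem:wreath}
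Suppose that the contents of $w_1,\ldots,w_m$ act trivially on $\Omega$, and let $Q$ be the permutation group induced by $F$ on $\Omega$.  If the lifted system
\begin{equation}\label{eq:lifted}
w_j^\omega=1, \qquad \omega\in\Omega,\ \ 1\leq j\leq m,
\end{equation}
has a solution in a group $L\supseteq G$, then $w_1=\cdots=w_m=1$ has a solution in the unrestricted wreath product $L\wr Q$, with $G$ embedded diagonally.
\end{lemma}

\begin{proof}
Regard $L\wr Q$ as the group of permutations of $L\times\Omega$ of the form
\[ (l,\omega)\mapsto(lf(\omega),\,\omega s), \qquad f:\Omega\to L,\ \ s\in Q, \]
acting on the right.  An element $g\in G$ acts by $(l,\omega)\mapsto(lg,\omega)$.  Given a solution $(z_{\omega,i})$ of (\ref{eq:lifted}), put
\[ X_i:(l,\omega)\mapsto(lz_{\omega,i},\,\omega x_i). \]
The inverse of $X_i$ sends $(l,\eta)$ to $(lz_{\eta x_i^{-1},i}^{-1},\,\eta x_i^{-1})$.  So if $r_j$ is the content of $w_j$, the definition of the lift gives
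\[ (l,\omega)\cdot w_j(X_1,\ldots,X_k)=(l\,w_j^\omega,\ \omega r_j)=(l,\omega). \qedhere \]
\end{proof}

\begin{remark}
If $\Omega$ is finite and some content $r_j$ lies in $F'$, then (\ref{eq:lifted}) is singular.  Indeed, the coefficients of $\partial_ir_j$ add up to zero, so $\sum_\omega\omega\cdot\partial_ir_j=0$ for every $i$.  This is why we must first work with an infinite set $\Omega$.
\end{remark}

\section{Closed paths over finite fields}\label{sec:paths}

Let $E\subseteq\A^h\times\A^h$ be the zero set of a family of polynomials with integer coefficients.  A \emph{path of length $\ell$} over a field $\Bbbk$ is a sequence $v_0,\ldots,v_\ell\in\Bbbk^h$ such that $(v_n,v_{n+1})\in E$ for $0\leq n<\ell$.  The path is \emph{closed} if $\ell\geq1$ and $v_\ell=v_0$.  The aim of this section is the following statement.

\begin{proposition}\label{prop:closedpath}
If $E$ has paths of every length over $\C$, then for all but finitely many primes $p$ it has a closed path over a finite field of characteristic $p$.
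\end{proposition}

The relation $v_{n+1}=v_n+1$ shows that there need be no closed path over $\C$.  In positive characteristic we can use a consequence of Hrushovski's twisted Lang--Weil estimate \cite{Hrushovski}, of which Varshavsky has given a geometric proof.

\begin{theorem}[{\cite[Theorem 0.1]{Varshavsky}}]\label{thm:frobenius}
Let $Y$ and $Z$ be irreducible schemes of finite type over $\overline{\F}_q$, with $Y$ defined over $\F_q$, and let $\pi_0,\pi_1:Z\to Y$ be dominant morphisms.  Let $\Phi_q$ be the $q$-power Frobenius map of $Y$.  For all sufficiently large $n$, there is a point $\zeta\in Z(\overline{\F}_q)$ such that
\[ \pi_1(\zeta)=\Phi_q^n(\pi_0(\zeta)). \]
\end{theorem}

Our set $E$ may be reducible, and its projections need not be dominant.  The next lemma, a Noetherian form of Poincar\'e recurrence, finds varieties to which the theorem applies.

\begin{lemma}\label{lem:recurrence}
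Suppose that $E$ has paths of every length over an algebraically closed field $\Bbbk$.  Then there are an integer $\ell\geq1$, an irreducible closed set $Y\subseteq\Bbbk^h$, and an irreducible closed set $Z$ of paths of length $\ell$ with both ends in $Y$, such that both endpoint maps $Z\to Y$ are dominant.
\end{lemma}

\begin{proof}
For a Zariski closed set $Y\subseteq\Bbbk^h$, let $n_\ell(Y)$ be the largest number of indices at which a path of length $\ell$ lies in $Y$, and set
\[ \rho(Y)=\limsup_{\ell\to\infty}\frac{n_\ell(Y)}{\ell}. \]
Then $\rho(\emptyset)=0$, $\rho(\Bbbk^h)=1$, and $\rho(Y_1\cup Y_2)\leq\rho(Y_1)+\rho(Y_2)$.  By the descending chain condition, there is a closed set $Y$ that is minimal subject to $\rho(Y)>0$.  It is nonempty and irreducible.  Write $\rho=\rho(Y)$, and fix an integer $M\geq4/\rho$.

We claim that for every proper closed subset $Y_0$ of $Y$, some path of length between $1$ and $M$ has both ends in $Y\setminus Y_0$.  By minimality, $\rho(Y_0)=0$.  Hence for infinitely many $\ell$ there is a path of length $\ell$ that visits $Y\setminus Y_0$ at least $\rho\ell/2$ times.  If successive visits were always more than $M$ steps apart, their number would be at most $\rho\ell/4+1$.  This is impossible for large $\ell$, and the claim follows.

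For each $\ell=1,\ldots,M$, the paths of length $\ell$ with both ends in $Y$ form a closed set.  These sets have finitely many irreducible components in total.  Suppose that on each component one of the two endpoint maps fails to be dominant.  Choose such a map for each component, and let $Y_0$ be the union of the closures of their images.  Since $Y$ is irreducible, $Y_0\neq Y$.  But every path of length between $1$ and $M$ with both ends in $Y$ has an end in $Y_0$, which contradicts the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:closedpath}]
The paths of a given length form an algebraic set defined over $\Q$.  By the Nullstellensatz, $E$ has paths of every length over $\overline\Q$.  Let $\ell$, $Y$ and $Z$ be given by Lemma~\ref{lem:recurrence} with $\Bbbk=\overline\Q$.  Both $Y$ and $Z$ are defined over some number field.

For all but finitely many primes $\mathfrak p$ of this field, the reductions $Y_{\mathfrak p}$ and $Z_{\mathfrak p}$ are defined and have the following properties.
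\begin{enumerate}
\item The points of $Z_{\mathfrak p}$ are paths of length $\ell$ with both ends in $Y_{\mathfrak p}$.
\item Both $Y_{\mathfrak p}$ and $Z_{\mathfrak p}$ are absolutely irreducible.
\item Both endpoint maps $Z_{\mathfrak p}\to Y_{\mathfrak p}$ are dominant.
\end{enumerate}
Property (1) is expressed by finitely many ideal memberships, so it survives once finitely many denominators are inverted.  Properties (2) and (3) hold in characteristic zero and are constructible conditions on the base \cite[9.7.7 and 9.6.1]{EGA}.  All but finitely many rational primes $p$ lie below such a $\mathfrak p$.

Let $\F_q$ be the residue field of $\mathfrak p$.  By Theorem~\ref{thm:frobenius}, there are an integer $n\geq1$ and a path $\zeta=(v_0,\ldots,v_\ell)$ over $\overline\F_p$ such that
\[ v_\ell=\Phi(v_0), \]
where $\Phi$ raises each coordinate to the power $q^n$.  The equations of $E$ have integer coefficients, so $\Phi$ sends paths to paths, and $\Phi^{i+1}(\zeta)$ begins where $\Phi^i(\zeta)$ ends.  The coordinates of $\zeta$ generate a finite field.  This field is stable under $\Phi$ and is fixed pointwise by $\Phi^t$ for some $t\geq1$.  The concatenation of $\zeta,\Phi(\zeta),\ldots,\Phi^{t-1}(\zeta)$ is the required closed path.
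\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:criterion}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Let $r_1,\ldots,r_m$ be the contents, and let $\Omega=\Z\times\{1,\ldots,e\}$ be the $F$-set given by Lemma~\ref{lem:onevariable}.  Represent $G$ by $d\times d$ permutation matrices.  These matrices are unitary, they have integer entries, and the representation is faithful over every field.

By Lemma~\ref{lem:exponents} and Lemma~\ref{lem:onevariable}(3), every finite subsystem of the lifted system (\ref{eq:lifted}) is nonsingular.  By Theorem~\ref{thm:GR}, every finite subsystem therefore has a solution in $\U(d)\subseteq\GL_d(\C)$.

We next encode solutions as paths.  Say that the unknowns $z_{(n,a),i}$ and the equations $w_j^{(n,a)}=1$ have \emph{level} $n$.  Since the action of $F$ commutes with the shift, the equations of level $n$ are obtained from those of level $0$ by adding $n$ to the level of every unknown.  Choose $R\geq1$ so that the equations of level $0$ involve only unknowns of levels $-R,\ldots,R$.

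Represent an unknown and its inverse by a pair of $d\times d$ matrices.  The values of the unknowns in $2R+1$ consecutive levels then form a point of $\A^h$, where $h=2d^2ek(2R+1)$.  Let $E\subseteq\A^h\times\A^h$ be the set of pairs $(v,v')$ such that
\begin{itemize}
\item the two matrices of each pair in $v$ are mutually inverse;
\item $v$, read as the levels $-R,\ldots,R$, satisfies the equations of level $0$;
\item the last $2R$ levels of $v$ are the first $2R$ levels of $v'$.
\end{itemize}
These conditions are polynomial equations with integer coefficients.

Given $\ell$, solve the equations of levels $0,\ldots,\ell-1$ in $\GL_d(\C)$, and set the remaining unknowns equal to the identity.  If $v_n$ lists the levels $n-R,\ldots,n+R$ of this assignment, then $v_0,\ldots,v_\ell$ is a path.  So $E$ has paths of every length over $\C$.  By Proposition~\ref{prop:closedpath}, for all but finitely many primes $p$ it has a closed path, say of length $\tau$, over a finite field $\F_q$ of characteristic $p$.

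Repeat this closed path to obtain a sequence $(v_n)_{n\in\Z}$ of period $\tau$, and give the unknowns of level $n$ the values in the middle level of $v_n$.  By the third condition above, $v_n$ lists the levels $n-R,\ldots,n+R$ of this assignment.  By the first two, we have a solution of the whole system (\ref{eq:lifted}) in $\GL_d(\F_q)$, and it satisfies
\[ z_{(n+\tau,a),i}=z_{(n,a),i}. \]

The action of $F$ descends to the finite set $\Omega_\tau=(\Z/\tau\Z)\times\{1,\ldots,e\}$.  The lifts of $w_j$ to $\Omega_\tau$ are obtained from its lifts to $\Omega$ by reducing levels modulo $\tau$.  Our periodic solution therefore solves the lifted system for $\Omega_\tau$.  The subgroup $N$ contains the contents and acts trivially on $\Omega_\tau$, so Lemma~\ref{lem:wreath} with $L=\GL_d(\F_q)$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G$ be finite, and let $w\in G*F$ have content $r\neq1$.  The derived series of a free group has trivial intersection, so $r\in F^{(c)}\setminus F^{(c+1)}$ for some $c\geq0$.  By Lemma~\ref{lem:magnus}, some derivative $\partial_ir$ has nonzero image $\delta$ in $\Z[F/F^{(c)}]$.

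Let $N$ be given by Proposition~\ref{prop:quotient}.  Then $F/N$ is virtually abelian and $r\in N$.  Moreover, $\partial_ir$ is nonzero in $\Z[F/N]$, a ring without zero divisors, so $\lambda\,\partial_ir=0$ implies $\lambda=0$.  Thus $r$ is independent modulo $N$.  Now apply Theorem~\ref{thm:criterion} to the regular permutation representation of $G$.
\end{proof}

\section{Systems and infinite groups}\label{sec:further}

For systems, the only additional ingredient is linear algebra over a division ring.

\begin{proof}[Proof of Corollary~\ref{cor:systems}]
Let $\Lambda=\Z[F/F^{(c)}]$, and let $J$ be the $m\times k$ matrix $(\partial_ir_j)$ over $\Lambda$.  The group $F/F^{(c)}$ has a finite normal series with torsion-free abelian factors.  Hence $\Lambda$ is a left and right Ore domain \cite[Proposition 2.5]{COT}.  Let $D$ be its division ring of fractions.

Clearing denominators on the left shows that the rows of $J$ remain independent over $D$, so $J$ has a right inverse over $D$.  Clearing denominators on the right gives a matrix $J'$ over $\Lambda$ and a nonzero $\delta\in\Lambda$ with
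\[ JJ'=\delta I_m. \]
Choose $N$ for this $\delta$ by Proposition~\ref{prop:quotient}.  If a row vector $\lambda$ over $\Z[F/N]$ satisfies $\lambda J=0$, then $\lambda\delta=0$, and so $\lambda=0$.  Thus the contents are independent modulo $N$, and Theorem~\ref{thm:criterion} applies.
\end{proof}

\begin{example}
Let $r_1$ and $r_2$ be nontrivial words in $x,y$ and in $x,z$ respectively, both lying in $F^{(c)}\setminus F^{(c+1)}$ for some $c\geq1$.  In $\Z[F/F^{(c)}]$, Fox's fundamental formula reads
\[ (\partial_xr_1)(x-1)+(\partial_yr_1)(y-1)=r_1-1=0. \]
This ring is a domain and the two derivatives are not both zero, so $\partial_yr_1\neq0$.  Likewise $\partial_zr_2\neq0$.  Since $\partial_zr_1=\partial_yr_2=0$, the two words are independent modulo $F^{(c)}$.  Hence any two equations over a finite group with these contents can be solved simultaneously in a finite overgroup, even if all three unknowns occur in both.
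\qed \end{example}

\begin{proof}[Proof of Corollary~\ref{cor:profinite}]
Let $B\to G$ be a finite quotient.  The image of $w$ in $G*F$ has the same content as $w$, so by Theorem~\ref{thm:main} it has a solution in a finite group $H_G\supseteq G$.  This gives a homomorphism $\Gamma\to H_G$ whose composition with $B\to\Gamma$ is the given quotient map.  Every finite quotient map of $\widehat B$ therefore factors through the image of $\widehat B$ in $\widehat\Gamma$, which proves injectivity.  If $B$ is residually finite, it follows that $B$ embeds in the residually finite group $\widehat\Gamma$, where $w=1$ has a solution.
\end{proof}

The hypothesis on the content cannot be weakened to that of Magnus's Freiheitssatz.  For $B=\langle a\rangle$ infinite cyclic, the equation
\[ (xax^{-1})\,a\,(xax^{-1})^{-1}=a^2 \]
has trivial content.  Although $B$ embeds in the resulting group $\Gamma$, Baumslag \cite{Baumslag} showed that $a$ dies in every finite quotient of $\Gamma$.

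Theorem~\ref{thm:main} can also be phrased as a property of a single group.  Hall's universal group $\mathcal H$ \cite{Hall} is the countable locally finite group that contains every finite group and in which every isomorphism between finite subgroups is induced by conjugation.

\begin{corollary}
If $w\in\mathcal H*F$ has nontrivial content, then the map $w:\mathcal H^k\to\mathcal H$ is surjective.
\end{corollary}

\begin{proof}
Given $b\in\mathcal H$, let $G$ be the finite subgroup generated by $b$ and the coefficients of $w$.  By Theorem~\ref{thm:main}, the equation $wb^{-1}=1$ has a solution in a finite group $H\supseteq G$.  Embed $H$ in $\mathcal H$, and then conjugate so that the embedding is the identity on $G$.
\end{proof}

Our argument gives no explicit bound on the order of the overgroup, because we do not estimate the length $\ell$ in Lemma~\ref{lem:recurrence}, the exceptional primes, or the size of the finite field.

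\begin{question}
How large must the finite overgroup in Theorem~\ref{thm:main} be, in terms of the order of $G$ and the length of $w$?
\end{question}

\end{document}
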